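\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\TB}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ret}{\mathcal{R}}
\newcommand{\flow}{\mathbf{g}}
\newcommand{\inj}{\mathbf{i}_{M}}
\newcommand{\dis}{\operatorname{d}}
\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Collars of random closed geodesics]{Collars of random closed geodesics in negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limiting distribution of the collar width of a random closed geodesic of length close to $r$ in a closed hyperbolic $n$-manifold, $n\ge 3$. Multiplied by $r^{2/(n-2)}$, the width converges to an explicit Weibull law which depends only on the dimension and the volume. In particular, the exponent $\frac{3}{n-2}$ of Luo and Markovi\'c can be lowered to $\frac{2}{n-2}$, and no further. We also treat arbitrary closed negatively curved manifolds of dimension at least three. There a random closed geodesic has a collar of polynomial width, and the non-simple closed geodesics are exponentially rare.
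\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge 3$ and negative sectional curvature. We scale the metric so that the curvature lies in $[-b^2,-1]$ for some $b\ge 1$.

\begin{definition}
A closed geodesic of length $\ell$ is a unit speed geodesic $\gamma:\R/\ell\mathbb Z\to M$, taken up to rotation of the circle. We write $\Gamma_{r,\epsilon}$ for the set of closed geodesics with $|\ell-r|<\epsilon$.
\end{definition}

\begin{definition}[\cite{l-m}]
Let $\dis_M$ and $\dis_\Sp$ be the distances on $M$ and on the circle. A closed geodesic $\gamma$ is $\delta$-collared if $\dis_M(\gamma(s),\gamma(t))=\dis_\Sp(s,t)$ whenever $\dis_M(\gamma(s),\gamma(t))<\delta$. The members of $\Gamma_{r,\epsilon}$ which fail to be $\delta$-collared form the set $\Gamma^\delta_{r,\epsilon}$.
\end{definition}

For hyperbolic $M$, Luo and Markovi\'c \cite{l-m} proved that $|\Gamma^\delta_{r,\epsilon}|/|\Gamma_{r,\epsilon}|\to 0$ when $\delta=r^{-\kappa}$ and $\kappa>\frac{3}{n-2}$. Our first theorem gives the true scale of the collar, and its distribution at that scale. Let $\omega_k$ be the volume of the unit ball in $\R^k$, and set
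\[
c_M=\frac{(n-1)\,\omega_{n-1}^2}{2n\,\omega_n\Vol(M)}.
\]

\begin{theorem}\label{thm-law}
Assume that $M$ is hyperbolic or, more generally, locally symmetric. Fix $\epsilon,x>0$, and put $\delta=x\,r^{-2/(n-2)}$. Then
\[
\lim_{r\to\infty}\frac{|\Gamma^\delta_{r,\epsilon}|}{|\Gamma_{r,\epsilon}|}=1-\exp\left(-c_M\,x^{n-2}\right).
\]
\end{theorem}

The set $\Gamma^\delta_{r,\epsilon}$ increases with $\delta$, so we obtain the sharp exponent.

\begin{corollary}
Let $M$ be as in Theorem \ref{thm-law}, and let $\delta=r^{-\kappa}$. Then $|\Gamma^\delta_{r,\epsilon}|/|\Gamma_{r,\epsilon}|$ tends to $0$ if $\kappa>\frac{2}{n-2}$, and to $1$ if $\kappa<\frac{2}{n-2}$.
\end{corollary}

\begin{remark}
Let $\delta(\gamma)$ be the largest $\delta\ge0$ for which $\gamma$ is $\delta$-collared. In a closed hyperbolic $3$-manifold, $r^2\delta(\gamma)$ converges in law to an exponential variable with mean $4\Vol(M)/\pi$.
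\end{remark}

The second theorem needs no symmetry and no pinching.

\begin{theorem}\label{thm-general}
For every $M$ there is $\alpha\in(0,n-2]$ with the following property. Given $\epsilon>0$, there are $C,r_0>0$ such that
\[
\frac{|\Gamma^\delta_{r,\epsilon}|}{|\Gamma_{r,\epsilon}|}\le Cr^2\left(\delta+e^{-r/5}\right)^{\alpha}
\]
for all $r\ge r_0$ and $\delta>0$, and the proportion of non-simple geodesics in $\Gamma_{r,\epsilon}$ is at most $Cr^3e^{-\alpha r/4}$. If $M$ is locally symmetric one can take $\alpha=n-2$.
\end{theorem}

\begin{corollary}
In any closed negatively curved manifold of dimension at least three there are infinitely many simple closed geodesics. If $\kappa>2/\alpha$, then a random member of $\Gamma_{r,\epsilon}$ is $r^{-\kappa}$-collared with probability tending to one.
\end{corollary}

Besides \cite{l-m}, the closest work is that of Han and Yang \cite{h-y}. They show that in a hyperbolic manifold of finite volume the non-simple closed geodesics have exponential growth rate below $n-1$, with a gap depending only on $n$. For closed hyperbolic manifolds Theorem \ref{thm-general} gives the gap $\frac{n-2}{4}$. Unlike them, we do not treat cusps. All prime closed geodesics are known to be simple for generic metrics (Rademacher \cite{rademacher}) and in certain arithmetic manifolds (\cite{c-r}, \cite{d-m-p-v}). Limit laws of the same kind as Theorem \ref{thm-law} were found by Silverman and Brown \cite{s-b} for the closest pair among independent points, and by Coelho and Collet \cite{c-c} for two orbits of an expanding map; see also \cite{a-c-f-s}.

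\subsection{Notation and conventions}
Let $\pi:\TB\to M$ be the unit tangent bundle, with its Sasaki distance $\dis_\TB$ and geodesic flow $\flow_t$. For $v\in\TB$ we abbreviate $v(t)=\pi(\flow_tv)$. We write $\Lambda$ for the Liouville probability measure, $m$ for the Bowen--Margulis probability measure, and $h\ge n-1$ for the topological entropy. If $M$ is locally symmetric then $m=\Lambda$. The letters $C,c$ stand for positive constants which may change from line to line. They depend on $M$, and on other parameters only where we say so.

Let $\inj$ be the injectivity radius, and put $a=\min\{\inj,1\}/10$. Geodesic arcs of length at most $\inj$ are minimizing. Hence every $\gamma\in\Gamma^\delta_{r,\epsilon}$ has parameters $s,t$ with
\begin{equation}\label{eq-witness}
\dis_\Sp(s,t)>10a,\qquad \dis_M(\gamma(s),\gamma(t))<\delta.
\end{equation}
By Margulis \cite{margulis}, the number of prime closed geodesics of length at most $r$ is asymptotic to $e^{hr}/hr$. It follows that, for fixed $\epsilon$, the proportion of non-prime geodesics in $\Gamma_{r,\epsilon}$ is $O(re^{-hr/2})$, and
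\begin{equation}\label{eq-margulis}
|\Gamma_{r,\epsilon}|\sim Z_\epsilon\frac{e^{hr}}{r},\qquad Z_\epsilon=\int_{-\epsilon}^{\epsilon}e^{-h\tau}\,d\tau .
\end{equation}

\subsection{Returning unit vectors}

\begin{definition}
For $T,\delta>0$, let $\Ret^\delta_T$ be the set of $v\in\TB$ such that $\dis_M(v(t),v(s-T))<\delta$ for some $s,t\in[0,a]$. Let $\K^\delta_r$ be the set of $v\in\TB$ such that $\dis_M(v(s),v(t))<\delta$ for some $s,t\in[0,r]$ with $t-s\ge 3a$.
\end{definition}

The next estimate is the main step towards Theorem \ref{thm-general}. In variable curvature it is not a volume estimate, because $m$ may be singular with respect to $\Lambda$.

\begin{theorem}\label{thm-measure}
There are $C>0$ and $\alpha\in(0,n-2]$ such that
\[
m(\Ret^\delta_T)\le C\delta^\alpha
\]
for all $T\ge 2a$ and $\delta>0$. If $M$ is locally symmetric one can take $\alpha=n-2$.
\end{theorem}

If $v\in\K^\delta_r$, then $\flow_{ja}v\in\Ret^\delta_{(j-i)a}$ for some integers $i,j\in[0,r/a]$ with $j-i\ge2$. Since $m$ is invariant, for $r\ge1$ we get
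\begin{equation}\label{eq-K}
m(\K^\delta_r)\le Cr^2\delta^\alpha.
\end{equation}

\subsection{From unit vectors to closed geodesics}
Luo and Markovi\'c attach one Bowen ball to each non-collared geodesic. The following lemma uses their argument, but attaches about $D$ disjoint balls.

\begin{lemma}\label{lem-count}
There are $\rho,C,r_0>0$ such that for $r\ge r_0$, $1\le D\le r/20$ and $\delta>0$, the number of prime geodesics in $\Gamma^\delta_{r,\rho}$ is at most
\[
CD^{-1}e^{hr}\,m(\K^{\delta'}_r),\qquad\text{where }\ \delta'=\delta+Ce^{D-r/4}.
\]
\end{lemma}

For the limit law we cannot afford to lose a constant factor, so we count close approaches more carefully.

\begin{definition}\label{def-blocks}
Fix $0<\eta<1/2$, and put $a'=(1-\eta)a$. The blocks of $v\in\TB$ are the arcs
\[
\sigma_i(v)=\{v(t):\ ia\le t\le ia+a'\},\qquad i\in\mathbb Z.
\]
Let $I_r$ be the set of integers $i$ with $[ia,ia+a]\subset[\sqrt r,r-\sqrt r]$. We write $N^\delta_r(v)$ for the number of pairs $i<j$ in $I_r$ with $\dis_M(\sigma_i(v),\sigma_j(v))<\delta$.
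\end{definition}

Let $\nu_r$ be the law of the vector $\gamma'(t)$, where $\gamma$ is uniform in $\Gamma_{r,\epsilon}$ and $t$ is uniform on its circle. Set $\lambda(x)=(1-\eta)^2c_Mx^{n-2}$.

\begin{theorem}\label{thm-blocks}
Assume that $M$ is locally symmetric. Fix $\epsilon,\eta,x$, and put $\delta=xr^{-2/(n-2)}$. Then $\nu_r\{N^\delta_r=0\}\to e^{-\lambda(x)}$ as $r\to\infty$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm-law}}
Let $r$ be large, and let $\gamma\in\Gamma_{r,\epsilon}$. For each $t$, the intervals $[t+ia,t+ia+a']$, $i\in I_r$, are at mutual distance at least $\eta a>\delta$ on the circle. So $N^\delta_r(\gamma'(t))>0$ implies $\gamma\in\Gamma^\delta_{r,\epsilon}$.

Conversely, let $\gamma\in\Gamma^\delta_{r,\epsilon}$, and fix two parameters as in \eqref{eq-witness}. The intervals above cover a proportion $1-\eta-o(1)$ of the circle. Hence for a proportion at least $1-2\eta-o(1)$ of the values of $t$ both parameters are covered, necessarily by different intervals. Therefore
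\[
(1-2\eta-o(1))\frac{|\Gamma^\delta_{r,\epsilon}|}{|\Gamma_{r,\epsilon}|}\le\nu_r\{N^\delta_r>0\}\le\frac{|\Gamma^\delta_{r,\epsilon}|}{|\Gamma_{r,\epsilon}|}.
\]
We let $r\to\infty$ using Theorem \ref{thm-blocks}, and then let $\eta\to0$. \qed

\subsection{Proof of Theorem \ref{thm-general}}
By Lemma \ref{lem-count} and \eqref{eq-K}, the set $\Gamma^\delta_{r,\rho}$ contains at most
\[
CD^{-1}r^2e^{hr}\left(\delta+e^{D-r/4}\right)^\alpha
\]
prime geodesics. For $D=r/20$ this is $Cre^{hr}(\delta+e^{-r/5})^\alpha$. A non-simple geodesic is not $\delta$-collared for any $\delta>0$. Taking $D=1$ and $\delta=e^{-r/4}$, we see that at most $Cr^2e^{hr-\alpha r/4}$ prime geodesics in $\Gamma_{r,\rho}$ are non-simple.

Now cover $(r-\epsilon,r+\epsilon)$ by a bounded number of intervals of radius $\rho$, and divide by \eqref{eq-margulis}. The non-prime geodesics add $O(re^{-hr/2})$ to each proportion. This term is absorbed since $\alpha<h$. \qed

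\subsection{Outline and organization}
Section 2 collects standard facts about the flow and proves Lemma \ref{lem-count}.

Theorem \ref{thm-measure} occupies Sections 3 and 4. In Section 3 we show that the $\delta$-neighbourhood of a smooth curve in an unstable leaf has Margulis measure $O(\delta^\alpha)$. The flow need not be conformal on the leaf, so the curve need not look straight when it is magnified by the flow. We show that it nevertheless misses a ball of definite size at a positive proportion of times. In Section 4 we prove that the returning vectors in a piece of a leaf lie near a bounded number of smooth curves.

Theorem \ref{thm-blocks} occupies Sections 5 and 6. We first prove a Poisson law for $N^\delta_r$ with respect to $\Lambda$, allowing a weight which depends on the two ends of the arc. We then choose the weight so that it detects closed geodesics.

\section{Bowen balls along a non-collared geodesic}

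\subsection{Unstable leaves}
Let $W^u(v)$ be the strong unstable leaf through $v$. We give it the Riemannian metric pulled back by $\pi$, with distance $\dis^u$ and balls $B^u(v,s)$. Let $e_v:\R^{n-1}\to W^u(v)$ be the exponential map of the leaf at $v$, written in any orthonormal basis. Let $\D(s)$ be the ball of radius $s$ about $0$ in $\R^{n-1}$. The Bowen ball $B_r(v,s)$ is the set of $w$ with $\dis_\TB(\flow_tw,\flow_tv)<s$ for $0\le t\le r$. We use the following classical facts.

\begin{itemize}
\item[(A)] (See \cite{h-i}.) If $\xi$ is tangent to a strong unstable leaf, then $J(t)=D(\pi\circ\flow_t)\xi$ is a perpendicular Jacobi field, and for $s\le t$ we have
\[
e^{t-s}|J(s)|\le|J(t)|\le e^{b(t-s)}|J(s)|.
\]
Thus for $t\ge0$ the map $\flow_t$ expands $\dis^u$ by a factor between $e^t$ and $e^{bt}$.

\item[(B)] (See \cite{h-p-s}.) The local leaves are $C^\infty$ discs which vary continuously in the $C^\infty$ topology. By compactness we can fix $0<\rho<a/10$ so that every $e_v$ is a $2$-bi-Lipschitz diffeomorphism from $\D(10\rho)$ onto $B^u(v,10\rho)$. In these charts, the derivatives of any given order of $e_v$ and of $e_w^{-1}\circ\flow_t\circ e_v$ are bounded, uniformly in $v$, $w$ and bounded $t$.

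\item[(C)] (See \cite{margulis} and \cite[Chapter 20]{k-h}.) The leaves carry the Margulis measures $\mu$, which satisfy $\mu(\flow_tE)=e^{ht}\mu(E)$. For each fixed $s>0$, the numbers $\mu(B^u(v,s))$ lie between two positive constants. The local product structure of $m$ gives
\[
m(E)\le C\sup_{v\in\TB}\mu\left(E\cap B^u(v,\rho)\right),\qquad m(B_r(v,\rho))\ge ce^{-hr},
\]
for Borel sets $E\subset\TB$ and $r\ge0$. If $M$ is locally symmetric, then $\mu$ is a constant multiple of the Riemannian volume of the leaves.
\end{itemize}

A ball of radius $s\le1$ is mapped into a ball of radius $1$ by the flow for time $b^{-1}\log(1/s)$. Hence
\begin{equation}\label{eq-ball}
\mu(B^u(v,s))\le Cs^{h/b}.
\end{equation}

\subsection{Proof of Lemma \ref{lem-count}}
Let $\gamma\in\Gamma^\delta_{r,\rho}$ be prime, of length $\ell$, and take $s,t$ as in \eqref{eq-witness}. Place the origin of the circle at the midpoint of the longer arc between them. Then we may assume that $\ell/4\le s<t\le3\ell/4$ and $t-s>10a$. To $\gamma$ we attach the balls $B_r(\gamma'(j),\rho)$, for the integers $0\le j\le D$.

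Let $w\in B_r(\gamma'(j),\rho)$. The arcs of length $r$ issuing from $w$ and $\gamma'(j)$ have lifts which stay within $\rho$ of each other. By comparison with curvature $-1$, the point at time $\tau$ on one lift is within $Ce^{-\min\{\tau,r-\tau\}}$ of the other lift. The nearest point on the other lift has parameter within $2\rho$ of $\tau$. We apply this at $\tau=s-j$ and $\tau=t-j$, where $\min\{\tau,r-\tau\}\ge r/4-D-1$. Since $10a-4\rho\ge3a$, we find that $w\in\K^{\delta'}_r$.

We claim that all the attached balls are disjoint. Suppose that the balls centred at $u_1=\gamma_1'(j_1)$ and $u_2=\gamma_2'(j_2)$ meet. Choose lifts with $\dis(\tilde u_1(\tau),\tilde u_2(\tau))<2\rho$ on $[0,r]$. Let $\varphi_i$ be the deck transformation which translates the line of $\tilde u_i$ forward by the length of $\gamma_i$. Both lengths are within $\rho$ of $r$, so
\[
\dis\big(\varphi_1\tilde u_1(0),\varphi_2\tilde u_1(0)\big)<6\rho<\inj .
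\]
Thus $\varphi_1=\varphi_2$, and the two lines coincide. It follows that $\gamma_1=\gamma_2$ and $u_2=\flow_\tau u_1$ with $|\tau|<2\rho$. As $\gamma_1$ is prime and $D\le r/20$, this forces $j_1=j_2$.

Each geodesic therefore accounts for at least $D$ disjoint subsets of $\K^{\delta'}_r$, each of measure at least $ce^{-hr}$ by (C). \qed

\section{The measure of a neighbourhood of a curve}

For a smooth map on a ball or an interval, $\|\cdot\|_k$ denotes the supremum of the operator norms of its derivatives of orders $0,\dots,k$.

\subsection{Level sets}
The first two steps of the next proof show that a level set is mean porous, in the sense of Koskela and Rohde \cite{k-r}, with respect to the scales defined by the flow. The last step is a version of their principle that mean porous sets are small.

\begin{lemma}\label{lem-level}
There are an integer $k\ge2$ and constants $C,\beta>0$ with the following property. Let $F$ be a $C^k$ function on $B^u(v,6\rho)$ with $\|F\circ e_v\|_k\le1$. Then for every $\delta>0$ the set
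\[
Z=\left\{w\in B^u(v,4\rho):\ |F(w)|\le\delta,\ |dF(w)|\ge\delta^{1/4}\right\}
\]
satisfies $\mu(Z)\le C\delta^\beta$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Fix an integer $k>3b$, and then $L\ge1$ with $4(4e^{-L})^k\le e^{-3bL}$. On $W^u(v)$ consider the distances
\[
\dis_j(w,w')=\dis^u(\flow_{jL}w,\flow_{jL}w'),\qquad j\ge0,
\]
and their balls $B^u_j(w,s)$. We have $\dis_{j+1}\ge2\dis_j$ by (A). By (C), for fixed $s$ the measure $\mu(B^u_j(w,s))$ is comparable to $e^{-hLj}$. Put
\[
J=\left\lfloor\frac{\log(1/\delta)}{4bL}\right\rfloor .
\]

\emph{Step 1: there are many good times.} Let $w\in Z$ and $w_j=\flow_{jL}w$. On $\D(\rho)$ define
\[
F_j=F\circ\flow_{-jL}\circ e_{w_j},\qquad f_j=e_{w_j}^{-1}\circ\flow_{-L}\circ e_{w_{j+1}}.
\]
Then $f_j$ maps $\D(\rho)$ into itself, and $F_{j+1}=F_j\circ f_j$. Also $\|Df_j\|\le4e^{-L}$, and the higher derivatives of $f_j$ are bounded by (B). The chain rule gives
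\[
\|F_{j+1}\|_k\le(4e^{-L})^k\|F_j\|_k+C\|F_j\|_{k-1}.
\]
On $\D(\rho)$ the interpolation inequality $\|\cdot\|_{k-1}\le\theta\|\cdot\|_k+C(\theta)\|\cdot\|_0$ holds for every $\theta>0$. Taking $\theta$ small, we obtain an inequality of Lasota--Yorke type,
\begin{equation}\label{eq-LY}
\|F_{j+1}\|_k\le\tfrac12e^{-3bL}\|F_j\|_k+C_1\|F_j\|_0 .
\end{equation}
Let $c_1=e^{-3bL}/(2C_1)$. We call $j\in\{0,\dots,J-1\}$ good for $w$ if $\|F_j\|_0\ge c_1\|F_j\|_k$, and we let $q(w)$ be the number of good $j$. By \eqref{eq-LY}, the ratio $\|F_{j+1}\|_k/\|F_j\|_k$ is at most $e^{-3bL}$ if $j$ is not good. In all cases it is at most $C_2e^{-3bL}$, for a constant $C_2>1$. Since $\|F_0\|_k\le C$, we have
\[
\|F_J\|_k\le C\,C_2^{\,q(w)}e^{-3bLJ}.
\]
On the other hand, (A) shows that for $j\le J$
\begin{equation}\label{eq-lower}
\|F_j\|_k\ge\|DF_j(0)\|\ge e^{-bLj}\delta^{1/4}\ge\delta^{1/2}\ge e^{-2bL(J+1)}.
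\end{equation}
Comparing the last two displays, we get
\begin{equation}\label{eq-many}
q(w)\ge cJ-C\qquad\text{for all }w\in Z.
\end{equation}

\emph{Step 2: a good time produces a hole.} Let $j$ be good for $w$. The function $|F_j|$ attains its maximum at a point of the closure of $\D(\rho)$, and its Lipschitz constant is at most $\|F_j\|_k$. On the part of $\D(\rho)$ within $c_1/2$ of that point, \eqref{eq-lower} gives
\[
|F_j|\ge\tfrac12c_1\|F_j\|_k\ge\tfrac12c_1\delta^{1/2}>\delta.
\]
This part contains a ball of definite radius. So there are a constant $s_0>0$ and a point $w^*$ with
\begin{equation}\label{eq-hole}
B^u_j(w^*,2s_0)\subset B^u_j(w,\rho)\setminus Z.
\end{equation}

\emph{Step 3: packing the holes.} Let $Y_j$ be the set of $w\in Z$ for which $j$ is good. It is a Borel set, since the norms of $F_j$ depend continuously on $w$. Choose a maximal subset $P_j\subset Y_j$ whose points are at mutual $\dis_j$-distance at least $1$. To each $y\in P_j$ assign the hole $B^u_j(y^*,s_0)$ given by \eqref{eq-hole}.

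The holes of a given level $j$ are disjoint, and each has measure at least $ce^{-hLj}$. A point $z$ in a hole of level $j$ satisfies $s_0\le\dis_j(z,Z)\le1$. Since $\dis_{j+1}\ge2\dis_j$, this can happen for only a bounded number of $j$. Thus the holes of all levels together have bounded overlap. If $j\ge i$ and $y\in P_j\cap B^u_i(z,2)$, then the hole of $y$ lies in $B^u_i(z,3)$. Hence there is a constant $A$ such that, for all $i\ge 0$ and $z\in W^u(v)$,
\begin{equation}\label{eq-packing}
\sum_{j\ge i}\ \sum_{y\in P_j\cap B^u_i(z,2)}e^{-hLj}\le Ae^{-hLi}.
\end{equation}

Suppose that $w\in Y_{j_1}\cap\dots\cap Y_{j_p}$, where $j_1<\dots<j_p$. Choose $y_l\in P_{j_l}$ with $\dis_{j_l}(w,y_l)<1$, and put $j_0=0$, $y_0=v$. Then $y_{l+1}\in B^u_{j_l}(y_l,2)$ for $0\le l<p$. Moreover $w$ lies in $B^u_{j_p}(y_p,1)$, which has measure at most $Ce^{-hLj_p}$. We sum over all such chains, applying \eqref{eq-packing} first to $(j_p,y_p)$, then to $(j_{p-1},y_{p-1})$, and so on. This yields
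\[
\int_Z\binom{q(w)}{p}\,d\mu(w)=\sum_{j_1<\dots<j_p}\mu(Y_{j_1}\cap\dots\cap Y_{j_p})\le CA^p,
\]
with $C$ independent of $p$. The bound on the integral also holds for $p=0$. Multiplying by $(2A)^{-p}$ and summing over $p$, we find
\[
\int_Z\Big(1+\frac1{2A}\Big)^{q(w)}d\mu(w)\le2C.
\]
By \eqref{eq-many} we conclude that $\mu(Z)\le Ce^{-cJ}\le C\delta^\beta$ for some $\beta>0$.
\end{proof}

\subsection{Curves}
The curves we shall meet may have critical points. We handle these with Taylor polynomials, as in Yomdin's quantitative Sard theorem \cite{yomdin}. Let $U_\delta(E)$ denote the $\delta$-neighbourhood of a set $E\subset\R^{n-1}$.

\begin{lemma}\label{lem-curve}
There is $\alpha\in(0,n-2]$ with the following property. Let $\zeta:[0,1]\to\D(2\rho)$ be smooth, with $\|\zeta\|_l\le A_l$ for all $l$. Then for all $v\in\TB$ and $0<\delta<\rho$,
\[
\mu\big(e_v(U_\delta(\zeta[0,1]))\big)\le C\delta^\alpha,
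\]
where $C$ depends only on $M$ and the sequence $(A_l)$. If $M$ is locally symmetric one can take $\alpha=n-2$.
\end{lemma}

\begin{proof}
The neighbourhood is covered by $C/\delta$ balls of radius $2\delta$. In the locally symmetric case each of them has measure $O(\delta^{n-1})$, which proves the last assertion.

In general, take $k,\beta$ from Lemma \ref{lem-level}, and assume that $\delta$ is small. Put
\[
\theta=\delta^{\,\min\{1/(10k),\,\beta/2\}}\ge\delta .
\]
We treat separately the slow set $S=\{s:|\zeta'(s)|\le\theta\}$ and its complement.

Fix an integer $l\ge2b/h$, and cut $[0,1]$ into $O(\theta^{-1/l})$ intervals of length at most $\theta^{1/l}$. On each of them $\zeta'$ is within $A_{l+1}\theta$ of a vector valued polynomial $p$ of degree less than $l$. The part of $S$ in this interval lies in the set where $|p|^2\le(1+A_{l+1})^2\theta^2$. That set has at most $2l$ components, and $|\zeta'|\le C\theta$ on each of them. Thus $U_\delta(\zeta(S))$ is covered by $C\theta^{-1/l}$ balls of radius $C\theta$. By \eqref{eq-ball}, its image under $e_v$ has measure at most $C\theta^{h/(2b)}$.

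Next cut $[0,1]$ into $O(1/\theta)$ closed intervals of length at most $\theta/(2nA_2)$. Let $I$ be one of them which is not contained in $S$. After permuting the coordinates we have $|\zeta_1'|\ge\theta/(2n)$ on $I$. Since $n\ge3$ there is a second coordinate, and we set $\phi=\zeta_2\circ(\zeta_1|_I)^{-1}$. The derivatives of $\phi$ up to order $k$ are $O(\theta^{-2k})$. Extend $\phi$ to a $C^k$ function on $\R$ using its Taylor polynomials of degree $k$ at the ends of $\zeta_1(I)$. Define $F$ by
\[
F(e_v(y))=c\,\theta^{2k}\big(y_2-\phi(y_1)\big),\qquad y\in\D(6\rho),
\]
with the constant $c$ so small that $\|F\circ e_v\|_k\le1$. The function $F\circ e_v$ vanishes on $\zeta(I)$. So on $e_v(U_\delta(\zeta(I)))$ we have $|F|\le\delta$, and also
\[
|dF|\ge\tfrac12c\,\theta^{2k}\ge\tfrac12c\,\delta^{1/5}\ge\delta^{1/4}.
\]
By Lemma \ref{lem-level} this set has measure at most $C\delta^\beta$. The sum over all $I$ is at most $C\theta^{-1}\delta^\beta\le C\delta^{\beta/2}$. Both contributions are bounded by a positive power of $\delta$ which depends only on $M$.
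\end{proof}

\section{The measure of the set of returning vectors}

When a vector moves in its unstable leaf, a later point of its geodesic moves strictly faster than an earlier one. This makes the equation for a self-intersection non-degenerate, whatever the angle between the two strands.

\begin{lemma}\label{lem-return}
There are constants $C,\delta_0>0$ and a sequence $(A_l)$ with the following property. For $v\in\TB$, $T\ge2a$ and $0<\delta\le\delta_0$, the set $\D(\rho)\cap e_v^{-1}(\Ret^\delta_T)$ lies in the $C\delta$-neighbourhood of at most $C$ smooth curves $\zeta:[0,1]\to\D(2\rho)$, each satisfying $\|\zeta\|_l\le A_l$ for all $l$.
\end{lemma}

\begin{proof}
In this proof, uniform means independent of $v$, $T$ and $\delta$. For $z=(y,t,s)$ in $\Omega=\D(2\rho)\times(-a,2a)^2$, put
\[
P(z)=\pi\big(\flow_te_v(y)\big),\qquad Q(z)=\pi\big(\flow_{s-T}e_v(y)\big).
\]
The derivatives of $P$ of each order are uniformly bounded by (B). We claim the same for $Q$. Write $T=3j+T'$ with $j$ an integer and $0\le T'<3$, and let $v_i=\flow_{-3i}v$. Then $\flow_{-T}\circ e_v=\flow_{-T'}\circ e_{v_j}\circ G_j$, where
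\[
G_i=f_i\circ\dots\circ f_1,\qquad f_i=e_{v_i}^{-1}\circ\flow_{-3}\circ e_{v_{i-1}}.
\]
The maps $f_i$ send $\D(2\rho)$ into itself, have uniformly bounded derivatives, and satisfy $\|Df_i\|\le4e^{-3}<1/2$. Suppose that the derivatives of all the $G_i$ of order less than $l$ are uniformly bounded. Then the chain rule gives $\|D^lG_i\|\le\frac12\|D^lG_{i-1}\|+C(l)$, so those of order $l$ are uniformly bounded too. The claim follows by induction on $l$.

Let $X$ be the set of $z\in\D(\rho)\times[0,a]^2$ with $\dis_M(P(z),Q(z))<\delta$. The set in the lemma is the projection of $X$ to the first factor. Fix $z_0=(y_0,t_0,s_0)\in X$. Using normal coordinates on $M$ centred at $P(z_0)$, define
\[
\Psi(z)=\big(P(z)-Q(z),\,s\big)\in\R^n\times\R
\]
on a ball of uniform radius about $z_0$.

Let $\xi\in\R^{n-1}$ and $\tau\in\R$, and let $J$ be the Jacobi field of $De_v(y_0)\xi$. At $z_0$ we have
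\[
DP(\xi,\tau,0)=J(t_0)+\tau\,\flow_{t_0}e_v(y_0),\qquad DQ(\xi,\tau,0)=J(s_0-T).
\]
The two terms in $DP$ are orthogonal. Since $t_0-(s_0-T)\ge a$, fact (A) gives $|J(s_0-T)|\le e^{-a}|J(t_0)|$. It also gives $|J(t_0)|\ge|\xi|/2$. The coordinates preserve lengths at $P(z_0)$, and distort them by a factor $1+O(\delta)$ at $Q(z_0)$. So for small $\delta_0$,
\[
|D(P-Q)(\xi,\tau,0)|\ge(1-e^{-a/2})\big(|\xi|^2/4+\tau^2\big)^{1/2}.
\]
Hence the square matrix $D\Psi(z_0)$ has a uniformly bounded inverse.

The inverse function theorem now provides uniform radii $r_1,r_2>0$ and a smooth map $\Theta:B(\Psi(z_0),2r_2)\to\Omega$, with uniformly bounded derivatives of each order, such that
\[
\Psi(B(z_0,r_1))\subset B(\Psi(z_0),r_2),\qquad\Theta\circ\Psi=\mathrm{id}\ \text{ on }B(z_0,r_1).
\]
For small $\delta_0$, the domain of $\Theta$ contains the segment $\{0\}\times[s_0-r_2,s_0+r_2]$. If $z=(y,t,s)\in X\cap B(z_0,r_1)$, then $\Psi(z)$ is within $C\delta$ of the point $(0,s)$ of this segment. So $z$ is within $C\delta$ of $\Theta(0,s)$. We take for $\zeta$ the first component of $s\mapsto\Theta(0,s)$, reparametrized affinely by $[0,1]$. Since $X$ is covered by a uniformly bounded number of balls $B(z_0,r_1)$ with $z_0\in X$, the lemma follows.
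\end{proof}

\subsection{Proof of Theorem \ref{thm-measure}}
It is enough to treat small $\delta$. Lemmas \ref{lem-return} and \ref{lem-curve} give $\mu(\Ret^\delta_T\cap B^u(v,\rho))\le C\delta^\alpha$ for all $v\in\TB$ and $T\ge2a$. The theorem follows from (C). \qed

\section{Close pairs of blocks on a long arc}

From now on $M$ is locally symmetric. We fix $\eta$ as in Definition \ref{def-blocks}, and allow constants to depend on it. The aim of this section is the following lemma.

\begin{lemma}\label{lem-poisson}
Let $\Phi$ be a continuous function on $\TB\times\TB$. Fix $x>0$, and put $\delta=xr^{-2/(n-2)}$. Then, as $r\to\infty$,
\[
\int_{\{N^\delta_r=0\}}\Phi(v,\flow_rv)\,d\Lambda(v)\ \longrightarrow\ e^{-\lambda(x)}\int\Phi\,d\Lambda^2 .
\]
The same holds for the set $\{N^\delta_r>0\}$, with $1-e^{-\lambda(x)}$ in place of $e^{-\lambda(x)}$.
\end{lemma}

\subsection{Three geometric estimates}

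\begin{lemma}\label{lem-three}
For small $\delta$ the following hold, uniformly over geodesic arcs $\sigma,\sigma'\subset M$ of length $a'$ and integers $i\ne j$.
\begin{itemize}
\item[(a)] $\Lambda\{v:\dis_M(\sigma_i(v),\sigma)<\delta\}=2c_M(a')^2\delta^{n-2}(1+O(\delta))$.
\item[(b)] $\Lambda\{v:\dis_M(\sigma_i(v),\sigma_j(v))<\delta\}\le C\delta^{n-2}$.
\item[(c)] $\Lambda\{v:\dis_M(\sigma_i(v),\sigma)<\delta,\ \dis_M(\sigma_j(v),\sigma')<\delta\}\le C\delta^{2(n-2)}$.
\end{itemize}
\end{lemma}

\begin{proof}
By invariance and symmetry we may assume that $i=0<j$.

(a) Let $U$ be the $\delta$-neighbourhood of $\sigma$. Every block which meets $U$ lies in the ball of radius $3a$ about an end of $\sigma$. So we may work in the universal cover, where $U$ is convex. The vectors based in $\overline U$ have measure $O(\delta^{n-1})$. Every other vector whose block meets $U$ can be written uniquely as $\flow_{-t}u$, where $0<t<a'$ and $u$ is an inward unit vector based on $\partial U$. In these coordinates (Santal\'o's formula)
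\[
d\Lambda=\frac{\cos\vartheta\ dt\,du\,d\mathrm{Area}}{n\omega_n\Vol(M)},
\]
where $\vartheta$ is the angle between $u$ and the inner normal. The integral of $\cos\vartheta$ over the inward hemisphere is $\omega_{n-1}$. The area of $\partial U$ is $(n-1)\omega_{n-1}a'\delta^{n-2}(1+O(\delta))$. Multiplying these proves (a).

(b) If $j=1$ the set is empty once $\delta<\eta a$. If $j\ge2$ it lies in $\flow_{-ja}(\Ret^\delta_{ja})$, and we apply Theorem \ref{thm-measure}.

(c) Let $U,U'$ be the $2\delta$-neighbourhoods of $\sigma,\sigma'$. Their volumes are $O(\delta^{n-1})$. Let $E$ be the set in question. For $v\in E$, the pairs
\[
(s,t)\in[-\delta,a'+\delta]\times[ja-\delta,ja+a'+\delta]
\]
with $v(s)\in U$ and $v(t)\in U'$ form a set of area at least $\delta^2$. For small $\delta$, the difference $t-s$ ranges over an interval $I\subset[\eta a/2,\infty)$ of length at most $1$. Let $S(\tau)$ be the area of a sphere of radius $\tau$ in the universal cover. Invariance of $\Lambda$ and polar coordinates give
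\begin{align*}
\delta^2\Lambda(E)&\le\int_I\Lambda\{v:v(0)\in U,\ v(\tau)\in U'\}\,d\tau\\
&=\frac1{\Vol(M)}\int_U\int_{U'}\ \sum_{\tilde q:\ \dis(\tilde p,\tilde q)\in I}\frac{1}{S(\dis(\tilde p,\tilde q))}\,dq\,dp .
\end{align*}
Here $\tilde p$ is one lift of $p$, and $\tilde q$ runs over the lifts of $q$. We have $S(\tau)\ge ce^{h\tau}$ for $\tau\ge\eta a/2$, and a ball of radius $\tau$ contains at most $Ce^{h\tau}$ lifts of $q$. So the sum is bounded, and $\delta^2\Lambda(E)\le C\delta^{2(n-1)}$.
\end{proof}

\subsection{Multiple mixing}
We use the theorem of Bj\"orklund, Einsiedler and Gorodnik \cite{b-e-g} in the following form. For each $q\ge 1$ there are $C,c>0$ and an integer $l$ such that
\[
\Big|\int\prod_{i=1}^q\phi_i\circ\flow_{t_i}\,d\Lambda-\prod_{i=1}^q\int\phi_i\,d\Lambda\Big|\le Ce^{-cL}\prod_{i=1}^q\|\phi_i\|_{C^l}
\]
for all smooth $\phi_1,\dots,\phi_q$ on $\TB$ and all times $t_1,\dots,t_q$ at mutual distance at least $L$. (Their theorem concerns actions of semisimple groups with strong spectral gap. It applies after passing to a finite cover of $M$, because the identity component of the isometry group of the universal cover is simple and the lattice is cocompact.)

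It follows that, with different $C,c>0$, every Lipschitz function $F$ on $\TB^q$ satisfies
\begin{equation}\label{eq-mixing}
\Big|\int F(\flow_{t_1}v,\dots,\flow_{t_q}v)\,d\Lambda(v)-\int F\,d\Lambda^q\Big|\le Ce^{-cL}\|F\|_{\mathrm{Lip}},
\end{equation}
where $\|F\|_{\mathrm{Lip}}$ is the supremum norm plus the Lipschitz constant. To see this, take a smooth partition of unity $(\chi_u)$ on $\TB$ at scale $s$, indexed by the points $u$ of an $s$-net. Replace $F$ by $\sum F(u_1,\dots,u_q)\chi_{u_1}\otimes\dots\otimes\chi_{u_q}$. The left side of \eqref{eq-mixing} is then seen to be at most $C(s+s^{-B}e^{-cL})\|F\|_{\mathrm{Lip}}$ for some $B=B(q)$. Now choose $s=e^{-cL/(B+1)}$.

\subsection{Proof of Lemma \ref{lem-poisson}}
By linearity and uniform approximation we may assume that $\Phi$ is positive and Lipschitz. Write $N=N^\delta_r$. We show that for every $k\ge0$
\begin{equation}\label{eq-moments}
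\int N(N-1)\cdots(N-k+1)\,\Phi(v,\flow_rv)\,d\Lambda(v)\ \longrightarrow\ \lambda(x)^k\int\Phi\,d\Lambda^2 .
\end{equation}
Consider the probability measures proportional to $\Phi(v,\flow_rv)\,d\Lambda(v)$. By the method of moments, \eqref{eq-moments} implies that under these measures $N$ converges in law to a Poisson variable with mean $\lambda(x)$. This gives the lemma.

The case $k=0$ follows from \eqref{eq-mixing}. Let $k\ge1$, and allow constants to depend on $k$, $x$ and $\Phi$. The integral in \eqref{eq-moments} is a sum over ordered $k$-tuples of distinct pairs $i<j$ from $I_r$. Each term is the integral of $\Phi(v,\flow_rv)$ over the set where all $k$ pairs of blocks are at distance less than $\delta$. Put $L_p=(\log r)^{p+1}$. We call a tuple separated if any two of its $2k$ indices differ by more than $L_1$.

\emph{Separated tuples.} There are $(1+o(1))\big(r^2/(2a^2)\big)^k$ of these. For each of them, the times $0$, $r$ and the $2k$ times $ia$ are at mutual distance at least $aL_1$. The function $\dis_M(\sigma_0(v),\sigma_0(w))$ is Lipschitz on $\TB^2$. We approximate the indicator of the set where it is less than $\delta$, from above and from below, by functions of Lipschitz norm $O(\delta^{-2})$. These can be chosen between the indicators for the thresholds $\delta-\delta^2$ and $\delta+\delta^2$. By \eqref{eq-mixing} and Lemma \ref{lem-three}(a), the tuple contributes
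\[
(1+O(\delta))\big(2c_M(a')^2\delta^{n-2}\big)^k\int\Phi\,d\Lambda^2+O\big(\delta^{-2}e^{-cL_1}\big).
\]
The last term decays faster than every power of $r$. Since $\delta^{n-2}=x^{n-2}r^{-2}$, the sum over separated tuples converges to the right side of \eqref{eq-moments}.

\emph{The remaining tuples.} As $\Phi$ is bounded, it suffices to show that the measures of the corresponding sets have sum $o(1)$. Fix such a tuple, and list its $2k$ indices in increasing order, with repetitions. There are $2k-1$ consecutive differences, so for some $p\in\{1,\dots,2k\}$ none of them lies in $(L_p,L_{p+1}]$. Cut the list at the differences larger than $L_{p+1}$. This produces $q$ clusters, each of diameter at most $2kL_p$. Let $u_1<\dots<u_q$ be their smallest elements.

Given $(v_1,\dots,v_q)\in\TB^q$, assign to an index $i$ in the $l$-th cluster the arc $\sigma_{i-u_l}(v_l)$. Let $\Delta(v_1,\dots,v_q)$ be the maximum, over the $k$ pairs, of the distance between the two arcs assigned to the pair. The set we must measure is
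\[
\{v:\ \Delta(\flow_{u_1a}v,\dots,\flow_{u_qa}v)<\delta\}.
\]
The Lipschitz constant of $\Delta$ is at most $e^{CL_p}$. By \eqref{eq-mixing}, the measure of this set is at most
\begin{equation}\label{eq-cluster}
\Lambda^q\{\Delta<2\delta\}+C\delta^{-1}e^{CL_p-cL_{p+1}}.
\end{equation}
Again the second term decays faster than every power of $r$.

Form the multigraph whose vertices are the clusters and whose edges are the $k$ pairs. Loops are allowed, and no vertex is isolated. Under $\Lambda^q$ the conditions imposed by different components are independent. Consider a component with $V$ vertices, and recall that $\delta^{n-2}=O(r^{-2})$. Choose a spanning tree, and integrate out its leaves one at a time using Lemma \ref{lem-three}(a). This bounds the probability of the conditions by $Cr^{-2(V-1)}$. For a single edge joining two vertices this is $Cr^{-V}$. For every other component the probability is at most $Cr^{-V-1}$, as we now check.
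\begin{itemize}
\item If $V\ge3$, then $2(V-1)\ge V+1$.
\item If $V=1$, there is a loop, and Lemma \ref{lem-three}(b) gives $Cr^{-2}$.
\item Suppose $V=2$ and there is a loop. Apply part (a) at the other vertex, and then part (b) to the loop. This gives $Cr^{-4}$.
\item Suppose $V=2$ and two edges join the vertices. They are distinct pairs, so in one of the two clusters they use different indices. Fix the vector of the other cluster, and apply part (c). This gives $Cr^{-4}$.
\end{itemize}
The tuple is not separated, so some vertex has degree at least two. Its component is not a single edge joining two vertices. Hence \eqref{eq-cluster} is $O(r^{-q-1})$. For given $p$ and $q$ there are $O(r^qL_p^{2k})$ tuples. So the remaining tuples contribute $O(r^{-1}(\log r)^C)$ in total, and \eqref{eq-moments} is proved. \qed

\section{Proof of Theorem \ref{thm-blocks}}

The idea of counting closed geodesics by mixing is due to Margulis \cite{margulis}. We carry it out by unfolding a kernel over conjugacy classes, as in the Selberg trace formula.

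\subsection{The kernel}
Let $G$ be the isometry group of the universal cover $\widetilde M$, and let $\Pi<G$ be the deck group. As $\widetilde M$ is a symmetric space of rank one, $G$ acts transitively on its unit vectors. Fix such a vector $v_0$, with compact stabilizer $H$. Then $\TB=\Pi\backslash G/H$, and the flow is right multiplication by a one-parameter group $A_t$ which commutes with $H$.

Let $N^s$ and $N^u$ be the stable and unstable horospherical subgroups. Both are unimodular and normalized by $H$. For $y\in N^s$ and $z\in N^u$ in compact sets, the elements $A_{-t}yA_t$ and $A_tzA_{-t}$ are within $O(e^{-t})$ of the identity when $t\ge0$. The conjugation $g\mapsto A_{-t}gA_t$ scales Haar measure by $e^{-ht}$ on $N^s$ and by $e^{ht}$ on $N^u$. The map
\[
\R\times N^s\times N^u\times H\to G,\qquad(t,y,z,k)\mapsto A_tyzk,
\]
is a diffeomorphism onto an open set. On that set the Haar measure of $G$ is $dt\,dy\,dz\,dk$, where $dk$ is a probability measure (see \cite[Chapters VII and VIII]{knapp}). Let $V$ be the volume of $\Pi\backslash G$.

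Choose non-negative continuous compactly supported functions $\chi^s$ on $N^s$, $\chi^u$ on $N^u$, and $\psi$ on $\R$. We require that $\chi^s$ and $\chi^u$ have integral one and are invariant under conjugation by $H$, and that
\begin{equation}\label{eq-psi}
\psi(\tau)\ge e^{-h\tau}\qquad\text{for }|\tau|\le\epsilon .
\end{equation}
Set $f(A_tyzk)=\psi(t)\chi^s(y)\chi^u(z)$, and extend $f$ by zero. It is a continuous, compactly supported, bi-$H$-invariant function on $G$. Thus
\[
\Phi(gv_0,g'v_0)=\sum_{\varphi\in\Pi}f(g^{-1}\varphi^{-1}g')
\]
defines a continuous function on $\TB\times\TB$, and
\begin{equation}\label{eq-mass}
V\int\Phi\,d\Lambda^2=\int_Gf=\int_\R\psi .
\end{equation}
Moving $A_\tau$ to the left produces two Jacobians which cancel, so we also have
\begin{equation}\label{eq-orbital}
\int_{N^s}\int_{N^u}f(y^{-1}zA_\tau)\,dz\,dy=\psi(\tau).
\end{equation}

\begin{lemma}\label{lem-unfold}
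There is $C_0>0$, depending on $\epsilon$ and $f$, with the following property. Let $E_r,E_r'\subset\TB$ be Borel sets. Assume that, for large $r$, we have $v\in E_r'$ whenever some $u\in E_r$ satisfies
\[
\dis_M(v(s),u(s))\le C_0e^{-\sqrt r}\qquad\text{for all }s\in[\sqrt r,r-\sqrt r].
\]
Then
\[
Z_\epsilon\limsup_{r\to\infty}\nu_r(E_r)\le\limsup_{r\to\infty}V\int_{E_r'}\Phi(v,\flow_rv)\,d\Lambda(v).
\]
\end{lemma}

\begin{proof}
Grouping the elements of $\Pi$ into conjugacy classes gives
\begin{equation}\label{eq-unfold}
V\int_{E_r'}\Phi(v,\flow_rv)\,d\Lambda(v)=\sum_{[\varphi]}\int_{\Pi_\varphi\backslash G}\mathbf 1_{E_r'}(gv_0)\,f(g^{-1}\varphi^{-1}gA_r)\,dg,
\end{equation}
where $\Pi_\varphi$ is the centralizer of $\varphi$ in $\Pi$. All terms are non-negative. We keep only the classes of prime geodesics $\gamma\in\Gamma_{r,\epsilon}$. For these $\Pi_\varphi=\langle\varphi\rangle$.

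Let $\gamma$ have length $\ell$. Choose $g_\gamma\in G$ so that $g_\gamma v_0$ is a lift of $\gamma'(0)$ tangent to the axis of $\varphi$. Then $B=g_\gamma^{-1}\varphi g_\gamma$ lies in $A_\ell H$. Consider the elements
\[
g=g_\gamma A_tyzk,\qquad0\le t<\ell .
\]
Left multiplication by $\varphi$ adds $\ell$ to the coordinate $t$, so they represent distinct points of $\langle\varphi\rangle\backslash G$. Substitute $z=Bz'B^{-1}$, so that $dz=e^{-h\ell}dz'$. By the bi-invariance of $f$,
\begin{equation}\label{eq-integrand}
f(g^{-1}\varphi^{-1}gA_r)=f\big(z^{-1}y^{-1}(B^{-1}yB)\,z'A_{r-\ell}\big).
\end{equation}
Restrict $(y,z')$ to a fixed compact set which contains the support of the integrand in \eqref{eq-orbital} for all $|\tau|\le\epsilon$. On this set $z$ and $B^{-1}yB$ tend to the identity as $r\to\infty$, uniformly in $\gamma$. By \eqref{eq-orbital} and the uniform continuity of $f$, the integral of \eqref{eq-integrand} over this set with respect to $dy\,dz'$ is $\psi(r-\ell)+o(1)$.

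For these $g$ and for $0\le s\le r$ we have
\[
gA_s=g_\gamma A_{t+s}\,(A_{-s}yA_s)\,(A_{-s}zA_s)\,k .
\]
The two factors in brackets are within $O(e^{-s})$ and $O(e^{s-r})$ of the identity, respectively. So the vector $v\in\TB$ represented by $g$ satisfies $\dis_M(v(s),\gamma(t+s))\le C_0e^{-\sqrt r}$ on $[\sqrt r,r-\sqrt r]$, for a suitable $C_0$. In particular $v\in E_r'$ whenever $\gamma'(t)\in E_r$.

By \eqref{eq-psi} we have $e^{-h\ell}\psi(r-\ell)\ge e^{-hr}$. Hence \eqref{eq-unfold} is at least
\[
(1-o(1))\,e^{-hr}\sum_{\gamma\in\Gamma_{r,\epsilon}\text{ prime}}\big|\{t\in[0,\ell):\gamma'(t)\in E_r\}\big| .
\]
The non-prime geodesics have proportion $o(1)$, so by \eqref{eq-margulis} this equals $Z_\epsilon\,\nu_r(E_r)+o(1)$.
\end{proof}

\subsection{End of the proof}
Let $0<x_-<x<x_+$, and put $\delta_\pm=x_\pm r^{-2/(n-2)}$. For large $r$ we have $|\delta_\pm-\delta|>2C_0e^{-\sqrt r}$. So Lemma \ref{lem-unfold} applies to the sets $E_r=\{N^\delta_r=0\}$ and $E_r'=\{N^{\delta_-}_r=0\}$. It also applies to $E_r=\{N^\delta_r>0\}$ and $E_r'=\{N^{\delta_+}_r>0\}$. Together with Lemma \ref{lem-poisson} and \eqref{eq-mass}, this gives
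\begin{align*}
\limsup_{r\to\infty}\nu_r\{N^\delta_r=0\}&\le e^{-\lambda(x_-)}\,Z_\epsilon^{-1}\int\psi,\\
\limsup_{r\to\infty}\nu_r\{N^\delta_r>0\}&\le\big(1-e^{-\lambda(x_+)}\big)Z_\epsilon^{-1}\int\psi .
\end{align*}
Subject to \eqref{eq-psi}, we can make $\int\psi$ as close to $Z_\epsilon$ as we like. Letting also $x_\pm\to x$, we bound the two upper limits by $e^{-\lambda(x)}$ and $1-e^{-\lambda(x)}$. The two probabilities add up to one, so $\nu_r\{N^\delta_r=0\}\to e^{-\lambda(x)}$. \qed

\end{document}
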